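# Clean intersections of conormal bundles with the zero section in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K_0$ be a closed connected $k$-dimensional submanifold of $\mathbb R^n$. We ask which connected submanifolds $K_1$ occur as the clean intersection of the zero section of $T^*\mathbb R^n$ with a Hamiltonian image of the conormal bundle of $K_0$. For $k\ge2$ and $n\ge 2k+1$ we give a complete answer: $K_1$ occurs if and only if there is an acyclic map $K_1\to K_0$ with vanishing Whitehead torsion. So the fundamental group and the smooth structure of the intersection can change, while a lens space cannot turn into a different lens space. The dimension range is sharp for odd $k$, because the cohomology class of the Gauss map of secants is preserved in every codimension. We also show that, for $n\geq 6$, any two embedded homotopy $k$-spheres of codimension at least three are related in this way.

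## 1 Introduction

**Backgrounds.** Suppose that two Lagrangian spheres in a symplectic $6$-manifold meet cleanly along a circle. Smith asked whether a Hamiltonian isotopy can change the knot type of this circle [GP, Question 1.5]. For an unknot and isotopies supported near the spheres, the answer is negative. This was proved in special cases in [SW, GP] and in general by Asplund–Li [AL].

The question has a version for conormal bundles which makes sense in any dimension. For a submanifold $K\subset\mathbb R^n$, put
$$L_K=\{(q,p)\in T^*\mathbb R^n \mid q\in K,\ p\perp T_qK\}.$$
It meets the zero section $\mathbb R^n$ cleanly along $K$. For closed connected submanifolds $K_0,K_1\subset \mathbb R^n$, we write
$$K_0\leadsto K_1$$
if $\varphi(L_{K_0})$ meets $\mathbb R^n$ cleanly along $K_1$ for some compactly supported Hamiltonian diffeomorphism $\varphi$. The problem is the following: *given $K_0$, for which $K_1$ does $K_0\leadsto K_1$ hold?*

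Okamoto [O1, O2] and Asano–Okamoto [AO] studied it for knots in $\mathbb R^3$, using Legendrian contact homology and microlocal sheaves. Their results are rigidity statements. For instance, an unknot stays an unknot. In higher dimensions even the topological type of $K_1$ is in question. Floer theory recovers the homology of a connected clean intersection [P], and also stable homotopy information [BB]. To our knowledge, the possible $K_1$ have not been determined in these dimensions.

**Main results.** We solve the problem when the codimension exceeds the dimension. A map $f\colon K_1\to K_0$ is called *simple acyclic* if it is an isomorphism on homology with coefficients in $\mathbb Z[\pi_1K_0]$ and its torsion in $\mathrm{Wh}(\pi_1K_0)$ vanishes.

**Theorem 1.1** (Theorem 5.1). *Let $\dim K_0=k\ge2$ and $n\ge 2k+1$. Then $K_0\leadsto K_1$ if and only if there exists a simple acyclic map $K_1\to K_0$.*

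For example, $S^k\leadsto K_1$ holds in this range exactly when $K_1$ is an integral homology $k$-sphere. The lowest dimensional change of topology given by the theorem is from $S^3$ to the Poincaré sphere in $T^*\mathbb R^7$. The reverse change is impossible.

The obstruction holds in every codimension, and there it also detects knotting. For orientable $K$, the Gauss map $(q,q')\mapsto (q-q')/|q-q'|$ defines a class $\gamma_K\in H_{2k-n+1}(K\times K,\Delta_K)$ (Definition 3.1).

**Theorem 1.2** (Proposition 2.5 and Theorem 3.2). *For any $n$ and $k\geq1$, if $K_0\leadsto K_1$, then there exists a simple acyclic map $f\colon K_1\to K_0$. If $K_0$ is orientable, $f$ can be chosen so that $(f\times f)_*\gamma_{K_1}=\gamma_{K_0}$.*

It follows that Theorem 1.1 fails for $n=2k$ whenever $k\ge3$ is odd (Proposition 5.5). In contrast, knotting of spheres is not detected at all.

**Theorem 1.3** (Theorem 5.2). *Let $n\ge6$ and $2\le k\le n-3$. If $K_0$ and $K_1$ are homotopy $k$-spheres in $\mathbb R^n$, then $K_0\leadsto K_1$.*

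In particular, Haefliger's knots $S^3\subset\mathbb R^6$ [H2] can be created and untied. This gives a positive answer to the analogue of Smith's question for Lagrangian $6$-spheres (Remark 5.3).

We outline the proofs. A generating function for $\varphi$ presents $K_1$ as the critical set of a Morse–Bott function on $K_0\times\mathbb R^N$, and this gives $f$. For the Gauss class we translate the zero section by a covector $p$ and use the difference of two copies of the generating function. This function sees the secants of $K_1$ for small $p$ and those of $K_0$ for large $p$, and it has no positive critical value. Conversely, $L_{K_0}$ can be tilted near $K_0$ into the graph of the differential of a function with one negative normal direction. That direction turns a one-sided h-cobordism into an s-cobordism, so the unwanted critical points cancel.

Several ingredients are known. The generating function is due to Chaperon [Ch] and Sikorav [Si]. Whitehead torsion was used for Lagrangian intersections in [EG, AK]; see [F] for related bounds by the stable Morse number. Flows of difference functions are used in [ST]. Simplifying a manifold or a function by stabilization goes back to Mazur [Ma] and, for perfect fundamental groups, to Damian [D]. Knotted tori of Hudson's type [Hu] served as test cases for conormal invariants in [O3].

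**Possible extension.** We prove nothing new about knots in $\mathbb R^3$. For $n\le 2k$ we do not obtain a full classification, only Theorems 1.2 and 1.3 and the sufficient conditions of Proposition 4.3. It would be interesting to know whether a stable cohomotopy version of $\gamma_K$ completes the classification in the metastable range.

**Organization of paper.** Section 2 constructs the map $f$. Section 3 proves the invariance of the Gauss class. Section 4 constructs Hamiltonian diffeomorphisms with prescribed clean intersections. Section 5 deduces the main results and gives examples. Appendix A recalls the construction of the generating function.

**Notations and conventions.**

- Manifolds and isotopies are smooth. Coefficients are $\mathbb Z$ unless stated.
- We identify $T^*\mathbb R^n$ with $\mathbb R^n\times\mathbb R^n$. Hamilton's equations are $\dot q=\partial_pH$, $\dot p=-\partial_qH$.
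- Submanifolds $L,L'$ meet *cleanly* along a submanifold $K$ if $L\cap L'=K$ and $T_xL\cap T_xL'=T_xK$ for all $x\in K$.

## 2 Generating function and simple acyclic map

### 2.1 Preliminaries

#### 2.1.1 Simple acyclic maps

**Definition 2.1.** Let $f\colon K'\to K$ be a cellular map of connected finite complexes, and let $\pi=\pi_1K$. Let $\hat K'$ be the pullback of the universal cover $\tilde K$. We call $f$ *acyclic* if $C_*(\hat K')\to C_*(\tilde K)$ is a chain homotopy equivalence over $\mathbb Z[\pi]$. We call it *simple acyclic* if, in addition, the torsion of this equivalence in $\mathrm{Wh}(\pi)$ is zero.

An acyclic map is onto on $\pi_1$ and induces an isomorphism on integral homology. Hence an acyclic map of closed manifolds preserves dimension and orientability. A simple acyclic map which is injective on $\pi_1$ is a simple homotopy equivalence. We use the composition and excision formulas for torsion from [Mi, Co].

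#### 2.1.2 Generating function

Write $\eta=(\eta^+,\eta^-)\in\mathbb R^N$ and $Q(\eta)=|\eta^+|^2-|\eta^-|^2$, where both factors have dimension at least $2$.

**Proposition 2.2.** *For every compactly supported Hamiltonian diffeomorphism $\varphi$ of $T^*\mathbb R^n$, there is a function*
$$S(q,p,\eta)=\langle q,p\rangle+Q(\eta)+\beta(q,p,\eta),$$
*with $\beta$ compactly supported, satisfying the following:*

- *$0$ is a regular value of $\partial_\eta S$.*
- *On $\Sigma=\{\partial_\eta S=0\}$, the map $(q,\partial_qS)\colon\Sigma\to T^*\mathbb R^n$ is a diffeomorphism.*
- *On $\Sigma$, we have $\varphi(q,\partial_qS)=(\partial_pS,p)$.*

This is standard, and we include the proof in Appendix A.

Suppose that $\varphi$ realizes $K_0\leadsto K_1$. Put $X=K_0\times\mathbb R^N$. For $x=(q,\eta)\in X$, write $S_p(x)=S(q,p,\eta)$.

**Lemma 2.3.**

1. *For every $p$, the map $x\mapsto\partial_pS$ is injective on the critical set of $S_p\colon X\to\mathbb R$.*
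2. *$S_0$ is Morse–Bott, and $e=\partial_pS|_{p=0}$ maps its critical set $C$ diffeomorphically onto $K_1$.*

*Proof.* A point $x$ is critical for $S_p$ if and only if $(q,p,\eta)\in\Sigma$ and $(q,\partial_qS)\in L_{K_0}$. So the diffeomorphism $(\partial_pS,p)\colon\Sigma\to T^*\mathbb R^n$ identifies the critical set with $\varphi(L_{K_0})\cap(\mathbb R^n\times\{p\})$. This proves (1) and shows that $e\colon C\to K_1$ is a diffeomorphism. Linearizing the same equations identifies the kernel of the Hessian of $S_0$ with $T\varphi(L_{K_0})\cap T\mathbb R^n=TK_1$. ∎

We define
$$f\colon K_1\xrightarrow{\ e^{-1}\ }C\subset K_0\times\mathbb R^N\longrightarrow K_0. \tag{1}$$

### 2.2 Morse–Bott function with connected critical set

Let $M$ be a closed connected manifold. Let $F=Q+\beta$ be a function on $M\times\mathbb R^N$ with $\beta$ and $d\beta$ bounded. Suppose that $F$ is Morse–Bott and that its critical set $C$ is connected.

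Put $j=\dim\eta^-$ and $\Omega=\{Q<0\}$. Let $u\in H^j(M\times\mathbb R^N,\Omega)$ be the pullback of a generator of $H^j(\mathbb R^N,\{Q<0\})$. For large $b$, let $D$ be the part of the descending manifold of $C$ lying in $\{F\ge-b\}$, with respect to a product metric. It is a closed disk bundle over $C$, and $\partial D\subset\{F=-b\}\subset\Omega$.

**Lemma 2.4.** *The class $u|_D$ is a Thom class of $D$, and the projection $C\to M$ is acyclic. If $\beta$ has compact support, the projection is simple acyclic.*

*Proof.* The flow $(e^{-t}\eta^+,e^t\eta^-)$ preserves $\Omega$, and it strictly decreases $F$ where $|\eta|$ is large. Hence $\{F\le-b\}\subset\Omega$ is a homotopy equivalence. Since $|dF|\ge1$ outside a compact set, Morse–Bott theory applies. It shows that
$$(D,\partial D)\to(M\times\mathbb R^N,\Omega)$$
is an isomorphism on homology and cohomology for every local system on $M$.

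With $\mathbb Z/2$ coefficients, the lowest non-zero degree shows that $D$ has rank $j$. With $\mathbb Z$ coefficients, $H^j(D,\partial D)$ is infinite cyclic and generated by $u|_D$. So $D$ is orientable and $u|_D$ is a Thom class. Capping with $u$ identifies the isomorphism above with the map on homology induced by $C\to M$. Thus this map is acyclic.

Now let $\beta$ have compact support, and put
$$Z=M\times\{|Q|\le b,\ |\eta^+||\eta^-|\le b\},\qquad Z_-=Z\cap\{Q=-b\}.$$
For large $b$, the support of $\beta$ lies in the interior of $Z$, and $|F|<b$ on it. The gradient of $F$ is tangent to the side $\{|\eta^+||\eta^-|=b\}$. Therefore $Z$ is obtained from a collar on $Z_-$ by attaching one Morse–Bott handle with core $D$, and $Z_-\cup D\to Z$ is a simple homotopy equivalence. The same holds for the function $Q$, with core $D_0=M\times D^j$.

With coefficients in $\mathbb Z[\pi_1M]$, we obtain two simple chain equivalences
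$$C_*(D,\partial D)\to C_*(Z,Z_-)\leftarrow C_*(D_0,\partial D_0).$$
The Thom isomorphisms $C_*(D,\partial D)\to C_{*-j}(C)$ and $C_*(D_0,\partial D_0)\to C_{*-j}(M)$ are simple, because they match the cells of a disk bundle with the cells of its base. Both are given by capping with $u$. So they carry the composite of the equivalences above to $C_*(C)\to C_*(M)$, up to chain homotopy. The torsion of this map is therefore zero. ∎

Applying the lemma to $S_0$ gives the first half of Theorem 1.2.

**Proposition 2.5.** *The map $f$ of (1) is simple acyclic.*

## 3 Gauss class from difference function

### 3.1 Definition of $\gamma_K$

Let $K\subset\mathbb R^n$ be closed, connected and orientable, of dimension $k\ge1$. The product orientation of $K\times K$ does not depend on the orientation of $K$. Let $\Delta_K$ be the diagonal, and define
$$g_K\colon (K\times K)\setminus\Delta_K\to S^{n-1},\qquad g_K(q,q')=\frac{q-q'}{|q-q'|}.$$
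Fix a generator $\omega\in H^{n-1}(S^{n-1})$.

**Definition 3.1.** The *Gauss class* $\gamma_K\in H_{2k-n+1}(K\times K,\Delta_K)$ is the Lefschetz dual of $g_K^*\omega$.

The diagonal is a retract of $K\times K$, so $H_*(K\times K)\to H_*(K\times K,\Delta_K)$ is onto. Dually, $g_K^*\omega$ extends to a class on $K\times K$.

### 3.2 Invariance of $\gamma_K$

**Theorem 3.2.** *If $K_0\leadsto K_1$ and $K_0$ is orientable, then the map $f$ of (1) satisfies $(f\times f)_*\gamma_{K_1}=\gamma_{K_0}$.*

*Proof.* Write $g_i=g_{K_i}$. Choose $a\in H^{n-1}(K_0\times K_0)$ extending $g_0^*\omega$. Since $f\times f$ has degree one, it suffices to show
$$(f\times f)^*a=g_1^*\omega\quad\text{on }(K_1\times K_1)\setminus\Delta_{K_1}. \tag{2}$$

Choose $\rho>1$ such that $\beta=0$ for $|p|\ge\rho-1$. Put
$$\bar Y=\{|p|\le\rho\}\times X\times X,\qquad Y=\bar Y\cap\{p\ne0\}.$$
For $x=(q,\eta)$ and $x'=(q',\eta')$, define
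$$W(p,x,x')=S_p(x)-S_p(x'),\qquad \bar Q=Q(\eta)-Q(\eta').$$
The function $W-\bar Q$ and its first derivatives are bounded on $\bar Y$. Consider the open subsets
$$\Omega=\{\bar Q>0\},\qquad U=\{\langle p,q-q'\rangle>0\}$$
of $Y$. Fix a large $b$, so that $Y\cap\{W\ge b\}\subset\Omega$.

Let $u\in H^N(Y,\Omega)$ be the pullback of a generator of $H^N(\mathbb R^{2N},\{\bar Q>0\})$. Let $\alpha=\omega-a\in H^{n-1}(Y)$, where $\omega$ is pulled back by $p/|p|$ and $a$ by $(q,q')$.

*Step 1: $\alpha\cup u$ restricts to zero in $H^*(U\cup\Omega,\Omega)$.*

On $U$ we have $q\ne q'$, and $p/|p|$ is never antipodal to $g_0(q,q')$. Hence $\alpha|_U=0$, and $\alpha$ lifts to $H^{n-1}(Y,U)$. Then $\alpha\cup u$ lifts to $H^*(Y,U\cup\Omega)$. The exact sequence of the triple gives the claim.

*Step 2: for $0<\varepsilon<b$, the class $\alpha\cup u$ restricts to zero on the pair $(Y\cap\{W\ge\varepsilon\},\,Y\cap\{W\ge b\})$.*

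We construct a bounded vector field $V$ near $\bar Y\cap\{\varepsilon\le W\le b\}$ such that:

- $dW(V)=1$.
- $V$ is tangent to $\{p=0\}$.
- $V$ points strictly outward along $\{|p|=\rho\}$.

These conditions are convex, so it suffices to construct $V$ locally. There are four cases.

- Where $(\eta,\eta')$ is large, take $V=p\,\partial_p+\lambda\nabla\bar Q$. Here $dW(\nabla\bar Q)\ge|\eta|^2+|\eta'|^2$ and $dW(p\,\partial_p)$ is bounded. So the function $\lambda$ determined by $dW(V)=1$ makes $V$ bounded.
- Let $0<|p|<\rho$. At a critical point of $W$, both $x$ and $x'$ are critical for $S_p$, and their values of $\partial_pS$ agree. By Lemma 2.3(1), $x=x'$, so $W=0$. Thus $dW\ne0$ where $W>0$.
- Let $p=0$. The function $S_0$ has a single critical value, because $C$ is connected. So $W|_{p=0}$ has no positive critical value, and we can take $V$ with no $p$-component.
- Let $|p|=\rho$. Nearby, $W=\langle p,q-q'\rangle+\bar Q$. If the derivative of $W$ along the boundary is non-zero, any outward vector can be corrected by a tangential one. Otherwise $\eta=\eta'=0$. Then $dW(p\,\partial_p)=W>0$, and we take a positive multiple of $p\,\partial_p$.

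Flow each point with $\varepsilon\le W\le b$ along $V$ until it reaches $\{W=b\}$ or $\{|p|=\rho\}$, and leave $\{W\ge b\}$ fixed. The stopping time is at most $b$. It is continuous because $V$ is transverse to both hypersurfaces. The flow preserves the condition $p\ne0$.

A point with $|p|=\rho$ and $W>0$ lies in $U\cup\Omega$. So we have deformed the given pair, inside $(Y,\Omega)$, into $(U\cup\Omega,\Omega)$. The claim follows from Step 1.

*Step 3: proof of (2).*

Put $W_0=W|_{p=0}$. It is Morse–Bott with connected critical set $C\times C$, which we identify with $K_1\times K_1$ by $e$. Apply Lemma 2.4 to $-W_0$, with $M=K_0\times K_0$ and $b+1$ in place of $b$. We obtain a disk bundle $\pi\colon D\to K_1\times K_1$ in $X\times X$ on which $u$ is a Thom class. On $D$, the function $W_0$ vanishes on the zero section, is positive elsewhere, and equals $b+1$ on $\partial D$.

Let $P$ be the complement of an open tubular neighborhood of $\Delta_{K_1}$, and let $D_P=\pi^{-1}(P)$. For $r\geq0$, define
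$$\sigma_r\colon D_P\to\bar Y,\qquad \sigma_r(z)=(r\,g_1(\pi z),\,z).$$
At a point $z=(x,x')$ of the zero section,
$$\frac{d}{dr}\Big|_{r=0}W(\sigma_r(z))=\langle g_1(e(x),e(x')),\,e(x)-e(x')\rangle=|e(x)-e(x')|>0 .$$
By compactness, for small $r>0$ the function $W\circ\sigma_r$ is positive on all of $D_P$, and it is at least $b$ on the sphere bundle. Step 2 now gives
$$0=\sigma_r^*(\alpha\cup u)=\pi^*\big(g_1^*\omega-(f\times f)^*a\big)\cup u|_{D_P}.$$
By the Thom isomorphism, (2) holds on $P$. This suffices, since $P$ is a deformation retract of the complement of the diagonal. ∎

## 4 Construction of clean intersections

### 4.1 From Morse–Bott functions to Hamiltonian diffeomorphisms

Let $\nu$ be the normal bundle of $K_0$. We identify its total space with an open tubular neighborhood of $K_0$. Given an orthogonal splitting $\nu=\nu^+\oplus\nu^-$, put
$$F_0(v)=|v^+|^2-|v^-|^2 .$$

**Lemma 4.1.**

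1. *If $K_0\leadsto K_1$ and $K_1'$ is isotopic to $K_1$ in $\mathbb R^n$, then $K_0\leadsto K_1'$.*
2. *Let $F\colon\nu\to\mathbb R$ be a Morse–Bott function which equals $F_0$ outside a compact set. If its critical set $K_1$ is connected, then $K_0\leadsto K_1$.*

*Proof.* (1) Let $\xi_t$ generate a compactly supported ambient isotopy from $K_1$ to $K_1'$. Take a compactly supported $\chi(p)$ equal to $1$ near $0$. The flow of the Hamiltonian $\chi(p)\langle p,\xi_t(q)\rangle$ preserves the zero section and restricts to this isotopy on it. Compose $\varphi$ with its time-one map.

(2) We first tilt $L_{K_0}$. Choose symmetric matrices $B_q$, depending smoothly on $q\in\mathbb R^n$, such that for $q\in K_0$ we have $B_q=\pm1$ on $\nu_q^\pm$ and $B_q=0$ on $T_qK_0$. Cut off the Hamiltonian $\frac12\langle B_qp,p\rangle$ outside a neighborhood of $K_0$ in $T^*\mathbb R^n$, and let $\psi$ be its time-one map.

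The map $\psi$ fixes the zero section pointwise, so $\psi(L_{K_0})\cap\mathbb R^n=K_0$. At $q\in K_0$, its differential is $(\dot q,\dot p)\mapsto(\dot q+B_q\dot p,\dot p)$. This carries $T_qK_0\times\nu_q$ to the graph of $B_q$. Hence, near $K_0$, the Lagrangian $\psi(L_{K_0})$ is the graph of $dh$, where $h$ and $dh$ vanish on $K_0$ and the Hessian of $h$ is $B_q$.

By the Morse–Bott lemma, there is a tubular neighborhood $T\cong\{|v|\le\delta\}\subset\nu$ in which $h=F_0/2$. For small $\delta$, there is $\kappa>0$ such that the part of $\psi(L_{K_0})$ lying over $T$ with $|p|<\kappa$ is exactly the graph of $dh$. This uses that $\psi(L_{K_0})$ is closed and embedded.

We next insert a small copy of $F$. For $s>0$, put $F_s(v)=s^2F(v/s)$ and $a_s=(F_s-F_0)/2$. The support of $a_s$ lies in $\{|v|=O(s)\}$, and $|da_s|=O(s)$. For small $s$, we regard $a_s$ as a function on $\mathbb R^n$, supported in $T$, with $|da_s|<\kappa$.

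Let $\theta$ be the time-one map of $\chi(p)a_s(q)$, where $\chi$ is compactly supported and equals $1$ for $|p|\le\kappa$. It sends $(q,0)$ to $(q,-da_s)$. Therefore $\theta^{-1}\psi(L_{K_0})$ meets the zero section exactly in the critical set of $h+a_s=F_s/2$ on $T$. The intersection is clean because $F_s$ is Morse–Bott.

This critical set is a fiberwise rescaled copy of $K_1$. It is isotopic to $K_1$ by the uniqueness of tubular neighborhoods, and (1) finishes the proof. ∎

### 4.2 Cancellation of critical points

We use the s-cobordism theorem [Mi] in its relative form. Let $Z$ be a compact cobordism of dimension at least $6$ from $Z_-$ to $Z_+$, with a product structure on its side boundary. If both inclusions $Z_\pm\to Z$ are homotopy equivalences and one of them is simple, then the product structure extends over $Z$. By duality, the hypothesis holds as soon as $Z_-\to Z$ is a simple homotopy equivalence and $Z_+\to Z$ is an isomorphism on $\pi_1$.

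**Lemma 4.2.** *Let $E$ be a compact connected manifold such that $\partial E$ is connected and $\pi_1\partial E\to\pi_1E$ is an isomorphism. Let $K_1\subset\operatorname{int}E$ have codimension at least $3$, and suppose that its inclusion is simple acyclic. Let $E_1$ be a closed tubular neighborhood of $K_1$, and put $V=E\setminus\operatorname{int}E_1$. Then:*

1. *$\partial E\to V$ is an isomorphism on $\pi_1$, and $\partial E_1\to V$ is simple acyclic.*
2. *If $K_1\to E$ is a homotopy equivalence and $\dim E\ge6$, then $V\cong\partial E_1\times[0,1]$.*

*Proof.* By general position, $\pi_1V\cong\pi_1E$ and $\pi_1\partial E_1\cong\pi_1K_1$. By excision, the pairs $(V,\partial E_1)$ and $(E,E_1)$ have the same based chain complex over $\mathbb Z[\pi_1E]$. This proves (1). In case (2), $\partial E_1\to V$ is a simple homotopy equivalence, and the s-cobordism theorem applies. ∎

**Proposition 4.3.** *Let $n\ge6$. Each of the following conditions implies $K_0\leadsto K_1$.*

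1. *$K_1\subset\nu$ has codimension at least $3$, and the inclusion is a simple homotopy equivalence.*
2. *$\nu=\nu'\oplus\mathbb R$, the submanifold $K_1$ lies in $\nu'$ with codimension at least $3$ in $\nu'$, and the inclusion is simple acyclic.*

*Proof.* In both cases we may rescale the fibers so that $|v|<1$ on $K_1$. Note that $\dim K_1=\dim K_0$, so the bundle containing $K_1$ has rank at least $3$.

(1) Apply Lemma 4.2(2) to $E=\{|v|^2\le2\}$. Let $F$ be the squared norm of the normal bundle of $K_1$ on $E_1$, a function without critical points on the product $V$, and $|v|^2$ outside $E$. Then Lemma 4.1 applies with $\nu^-=0$.

(2) Put $E=\{|v|^2\le2\}\subset\nu'$, and let $E_1$ and $V$ be as in Lemma 4.2. Choose $g\colon\nu'\to[0,\infty)$ such that:

- $E_1=g^{-1}[0,1]$, and near $E_1$ the function $g$ is the squared norm of the normal bundle of $K_1$.
- $V=g^{-1}[1,2]$.
- $g=|v|^2$ near $\partial E$ and outside $E$.

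The critical points of $g$ other than $K_1$ lie in the interior of $V$.

Take a compactly supported $\chi\colon\mathbb R\to[0,1]$ equal to $1$ on $[-1,1]$. On $\nu'\oplus\mathbb R$, define
$$F_1(v,z)=|v|^2+\chi(z/R)\,(g(v)-|v|^2)-z^2 .$$
It equals $|v|^2-z^2$ outside a compact set. For large $R$, we have $\partial_zF_1\ne0$ when $z\neq0$. So the critical points of $F_1$ are those of $g$, placed at $z=0$. All of them except $K_1$ lie in the interior of
$$Z=\{(v,z)\mid 1\le g(v)-z^2\le2,\ z^2\le2\},$$
and $F_1=g-z^2$ on $Z$.

Regard $Z$ as a cobordism from $Z_-=Z\cap\{F_1=1\}$ to $Z_+=Z\cap\{F_1=2\}$. On its side $\{z^2=2\}$ we have $3\le g\le4$, so $F_1$ defines a product structure there. We claim that $Z$ is an s-cobordism.

First, $Z$ collapses onto $V\times\{0\}$. Indeed, over $\{2\le g\le4\}$ it is the product of $\partial E$ with a planar region which collapses onto the segment $\{g=2,\ |z|\le1\}$. Over $V$ it is $\{z^2\le g-1\}$, which collapses vertically.

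Next, $Z_-=\{g=1+z^2,\ z^2\le2\}$ is the union of two copies $V_\pm$ of $g^{-1}[1,3]$, glued along $\partial E_1$. Each copy is $V$ with a collar attached. The copy of $V$ in $V_+$ is vertically homotopic in $Z$ to $V\times\{0\}$. Hence $V_+\to Z$ is a simple homotopy equivalence.

By Lemma 4.2(1), $\pi_1\partial E_1\to\pi_1V$ is onto. Van Kampen's theorem then shows that $V_+\to Z_-$ is an isomorphism on $\pi_1$. By excision, the chain complex of $(Z_-,V_+)$ is that of $(V_-,\partial E_1)$, which is acyclic with zero torsion. So $V_+\to Z_-$ is a simple homotopy equivalence, and therefore so is $Z_-\to Z$.

Finally, $Z_+$ is the product of $\partial E$ with an interval. So $Z_+\to Z$ is an isomorphism on $\pi_1$, by Lemma 4.2(1). This proves the claim.

By the s-cobordism theorem, we can change $F_1$ in the interior of $Z$ so that it has no critical point there. The resulting function is Morse–Bott with critical set $K_1$. Now apply Lemma 4.1 with $\nu^+=\nu'$ and $\nu^-=\mathbb R$. ∎

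## 5 Proof of main results

### 5.1 Classification of clean intersections

We quote two theorems on embeddings of a closed connected $k$-manifold $K$.

- (Haefliger [H1].) Let $k\ge3$. A map from $K$ to a connected manifold of dimension at least $2k$ which is onto on $\pi_1$ is homotopic to an embedding.
- (Whitney and Wu; see [Sk, Section 2].) Let $k\ge2$ and $n\ge2k+1$. Any two embeddings of $K$ in $\mathbb R^n$ are isotopic.

**Theorem 5.1.** *Let $\dim K_0=k\ge2$ and $n\ge2k+1$. Then $K_0\leadsto K_1$ if and only if there exists a simple acyclic map $K_1\to K_0$.*

*Proof.* Necessity is Proposition 2.5. Conversely, let $f\colon K_1\to K_0$ be simple acyclic. Then $\dim K_1=k$.

If $k=2$, the two surfaces have the same homology, so they are diffeomorphic. Hence they are isotopic in $\mathbb R^n$, and Lemma 4.1(1) applies.

Let $k\ge3$, so that $n\ge7$. The rank of $\nu$ exceeds $k$, so $\nu=\nu'\oplus\mathbb R$. The total space of $\nu'$ has dimension at least $2k$, and $f$ is onto on $\pi_1$. So $f$ is homotopic in $\nu'$ to an embedding. Its image $K_1'$ has codimension at least $k\ge3$ in $\nu'$. By Proposition 4.3(2), $K_0\leadsto K_1'$. Since $K_1'$ is diffeomorphic to $K_1$, the two are isotopic in $\mathbb R^n$. Lemma 4.1(1) gives $K_0\leadsto K_1$. ∎

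**Theorem 5.2.** *Let $n\ge6$ and $2\le k\le n-3$. If $K_0,K_1\subset\mathbb R^n$ are homotopy $k$-spheres, then $K_0\leadsto K_1$.*

*Proof.* We work in $S^n=\mathbb R^n\cup\{\infty\}$. This is harmless, since an isotopy of a submanifold of codimension at least $3$ can be perturbed to avoid $\infty$.

Let $m_i$ be a small meridian $(n-k-1)$-sphere of $K_i$. Both $m_0$ and $m_1$ bound embedded disks, so after an isotopy of $K_1$ we may assume that $m_1=m_0$. Let $E\cong S^k\times D^{n-k}$ be the complement of a thin open tubular neighborhood of $m_0$. Each $K_i$ links $m_0$ once, so $K_i\to E$ is a homotopy equivalence. It is simple because $\pi_1E=1$.

By Lemma 4.2(2), $E$ is a closed tubular neighborhood of $K_0$ with a collar attached. Hence $K_1$ can be isotoped inside $E$ into $\nu$, and then $K_1\to\nu$ is a simple homotopy equivalence. The theorem follows from Proposition 4.3(1) and Lemma 4.1(1). ∎

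**Remark 5.3.** The maps $\psi$ and $\theta$ in Lemma 4.1(2) can be supported in any given neighborhood of $K_0$. By [P, Proposition 3.4.1], every clean intersection is modeled near $K_0$ on a zero section and a conormal bundle. Now let two Lagrangian $6$-spheres in a symplectic manifold meet cleanly along an unknotted $S^3$. The proof of Theorem 5.2 gives a Hamiltonian isotopy of the second sphere, supported near this $S^3$, after which the intersection is clean and is any prescribed Haefliger knot in the first sphere.

### 5.2 Non-trivial examples

**Example 5.4.** Let $k\geq2$ and $n\ge2k+1$.

1. A degree one map from an integral homology $k$-sphere to $S^k$ is simple acyclic. So $S^k\leadsto K_1$ if and only if $K_1$ is an integral homology $k$-sphere. If $\pi_1K_1\ne1$, then $K_1\leadsto S^k$ fails, since $f$ must be onto on $\pi_1$. Thus the relation is not symmetric.
2. Simply connected $k$-manifolds are related if and only if they are homotopy equivalent. In particular, the Pontryagin classes of a clean intersection can change.
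3. An acyclic map between $3$-dimensional lens spaces is a homotopy equivalence. If it is simple, the lens spaces are diffeomorphic [Co]. So $L(7,1)\leadsto L(7,2)$ fails, although these spaces are homotopy equivalent. By Theorem 1.2, it fails in every codimension.

Lastly, we show that the range of Theorem 5.1 cannot be enlarged.

**Proposition 5.5.** *Let $k\ge3$ be odd. There are submanifolds $K_0,K_1\subset\mathbb R^{2k}$, both diffeomorphic to $S^1\times S^{k-1}$, such that neither $K_0\leadsto K_1$ nor $K_1\leadsto K_0$ holds.*

*Proof.* Let $K_0$ be the standard $S^1\times S^{k-1}$ in $\mathbb R^{k+1}\subset\mathbb R^{2k}$. Its Gauss map is not onto, so $\gamma_{K_0}=0$. Identify $\mathbb R^{2k}$ with $\mathbb C^k$, and put
$$K_1=\{(2+e^{i\theta})x\mid\theta\in\mathbb R/2\pi\mathbb Z,\ x\in S^{k-1}\subset\mathbb R^k\}.$$
It is embedded because $\operatorname{Re}(2+e^{i\theta})>0$.

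Consider the cycle
$$S^1\times S^{k-1}\times S^{k-1}\to(K_1\times K_1)\setminus\Delta_{K_1},\qquad(\theta,x,x')\mapsto\big((2+e^{i\theta})x,\,(2-e^{i\theta})x'\big).$$
On it, the Gauss map is $\Phi/|\Phi|$, where
$$\Phi(\theta,x,x')=2(x-x')+e^{i\theta}(x+x').$$
We compute its degree at $ie_1$, where $e_1=(1,0,\dots,0)$.

Since $x-x'\perp x+x'$, the equation $\operatorname{Re}\Phi=0$ forces $x=x'$ and $\cos\theta=0$. So the preimages of $ie_1$ are $(\pi/2,e_1,e_1)$ and $(3\pi/2,-e_1,-e_1)$. At the first point,
$$d\Phi(s,\xi,\xi')=-2se_1+2(\xi-\xi')+i(\xi+\xi'),\qquad \xi,\xi'\perp e_1 .$$
This is an isomorphism onto the real orthogonal complement of $ie_1$, so the point is regular.

The involution $(\theta,x,x')\mapsto(\theta+\pi,-x',-x)$ preserves $\Phi$ and exchanges the two preimages. It preserves orientation because $k-1$ is even. Hence the degree is $\pm2$, and $\gamma_{K_1}\ne0$.

An acyclic map between $K_0$ and $K_1$, in either direction, induces an isomorphism between the groups $H_*(K_i\times K_i,\Delta_{K_i})$. So Theorem 3.2 excludes both relations. ∎

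## A Appendix

### A.1 Proof of Proposition 2.2

Write $\varphi^{-1}=\psi_m\circ\dots\circ\psi_1$ with $m\ge3$, where each $\psi_j$ is a compactly supported symplectomorphism which is $C^1$-close to the identity. There is a compactly supported function $G_j$ such that $\psi_j(q_{j-1},p_{j-1})=(q_j,p_j)$ if and only if
$$q_{j-1}=q_j+\partial_pG_j(q_j,p_{j-1}),\qquad p_j=p_{j-1}+\partial_qG_j(q_j,p_{j-1}). \tag{3}$$

Put $q=q_m$ and $p=p_0$, and define
$$S'=\sum_{j=1}^m\big(\langle q_j,p_{j-1}\rangle+G_j(q_j,p_{j-1})\big)-\sum_{j=1}^{m-1}\langle q_j,p_j\rangle .$$
Set $q_0=\partial_{p}S'$ and $p_m=\partial_qS'$. Then the vanishing of the derivatives in $q_j,p_j$ for $1\le j\le m-1$ is exactly the system (3) for all $j$. A solution of this system is freely determined by $(q_m,p_m)$, and the same holds for its linearization. So $S'$ has the three required properties.

Use $\eta=(q_j-q,\ p_{j-1}-p_j)_{1\le j\le m-1}$ as the auxiliary variable. Then
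$$S'=\langle q,p\rangle+\sum_{j=1}^{m-1}\langle q_j-q,\,p_{j-1}-p_j\rangle+\beta',\qquad\beta'=\sum_{j=1}^m G_j(q_j,p_{j-1}).$$
After a linear change of $\eta$, the middle term is $Q(\eta)$. The function $\beta'$ and its first derivatives are bounded. When $\eta$ stays in a bounded set, $\beta'$ vanishes for large $(q,p)$.

Take a compactly supported $\chi$ equal to $1$ on $[-1,1]$, and put $\beta=\chi(|\eta|/R)\beta'$. It has compact support. For large $R$, neither $Q+\beta$ nor $Q+\beta'$ has a critical point in $\eta$ with $|\eta|\ge R$. So $S=\langle q,p\rangle+Q+\beta$ has the same set $\Sigma$ as $S'$, and it agrees with $S'$ near $\Sigma$. ∎
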